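# Small steady waves on deep water are Stokes waves: spatial dynamics without exponential localization

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every two-dimensional steady irrotational gravity wave of small height or small slope on infinitely deep water is flat or a Stokes wave. No periodicity, symmetry or decay is assumed. This follows from a classification of all small solutions of reversible convolution equations near a simple pair of roots. The classification needs only a $C^1$ nonlinearity and a kernel with two moments, up to an arbitrary even low-frequency part. We show that two moments are optimal. We also show that the nonlocal center manifold theorem is false for every subexponential rate of decay.

## 1. Introduction

### 1.1 What was known

A center manifold theorem constructs small solutions and shows that there are no others. Kirchgässner [11] brought this tool to elliptic problems in strips, and it describes all small steady water waves on finite depth [7]. Faye and Scheel [8] extended it to convolution equations whose kernel $K$ satisfies $e^{\delta|x|}(|K|+|K'|)\in L^1$ for some $\delta>0$.

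Under the same condition, Cannon and Scheel [6] obtained optimal regularity and a Lyapunov center theorem with uniqueness. It says that if $K$ is even, the nonlinearity is $C^1$, and the only real roots of the symbol are one simple pair, then all small solutions are periodic. They asked whether moment conditions can replace exponential localization. The difficulty they single out is to capture *all* bounded solutions [6, §6]. Moment conditions had been used to construct particular solutions [13].

The classical problem without exponential localization is that of waves on infinitely deep water. Its symbol contains $|\xi|$, and its kernel decays like $x^{-2}$. The spatial dynamics has essential spectrum filling the real line, and center manifold reduction is unavailable [3, 7]. The following is known.

- Nekrasov and Levi-Civita constructed a curve of small symmetric periodic waves, the Stokes waves (see [15]). Local bifurcation theory makes them unique among small periodic waves of nearby period.
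- Solitary waves do not exist, by results of Hur and of Ifrim and Tataru [10].
- At large amplitude there are subharmonic bifurcations [4]. With surface tension there are arbitrarily small quasiperiodic waves [9].

To my knowledge, small gravity waves on deep water had not been classified without a periodicity or decay assumption.

### 1.2 Results

A *steady wave* with speed $c>0$ and gravity $g>0$ consists of a surface $\eta\in C^1(\mathbb R)$ and a stream function $\psi\in C^1(\overline\Omega)$, where $\Omega=\{y<\eta(x)\}$. We require that $\nabla\psi$ is bounded and that

$$
\begin{gathered}
\Delta\psi=0\ \text{ in }\Omega,\qquad \nabla\psi\to(0,-c)\ \text{ as }y\to-\infty,\\
\psi=0\ \text{ and }\ \tfrac12|\nabla\psi|^2+gy=\text{const}\ \text{ on }y=\eta(x).
\end{gathered}\tag{1}
$$

**Theorem 1.** There is an absolute constant $\varepsilon>0$ with the following property. If a steady wave satisfies

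$$
\sup\eta-\inf\eta<\varepsilon c^2/g\qquad\text{or}\qquad \sup|\eta'|<\varepsilon ,
$$

then it is flat or a translate of a small-amplitude Stokes wave. In particular, it is periodic and symmetric.

We deduce this from a theorem on systems

$$
u=K*f(u),\qquad u:\mathbb R\to\mathbb R^n. \tag{2}
$$

Here $K\in L^1(\mathbb R;\mathbb R^{n\times m})$, and $f$ is a $C^1$ map from a neighborhood of $0\in\mathbb R^n$ to $\mathbb R^m$ with $f(0)=0$. Bounded solutions are automatically continuous. Put

$$
A=Df(0),\quad \hat K(\xi)=\int K(x)e^{-i\xi x}dx,\quad M(\xi)=I-\hat K(\xi)A,\quad d=\det M .
$$

We normalize the critical wave number to be $1$ and assume:

- **(H1)** $K=K_0+K_1$, where $\int(1+x^2)|K_1|\,dx<\infty$, and $K_0\in L^1$ is even with $\operatorname{supp}\hat K_0\subset(-1,1)$.
- **(H2)** There are linear involutions $R$ of $\mathbb R^n$ and $S$ of $\mathbb R^m$ with $f(Ru)=Sf(u)$ and $K(-x)=RK(x)S$.
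- **(H3)** The real zeros of $d$ are exactly $\pm1$, and $d'(1)\ne0$.

**Theorem 2.** Assume (H1)–(H3). There are $a_0,\varepsilon>0$ and a continuous curve $a\mapsto(\omega_a,U_a)$, $0\le a\le a_0$, with $(\omega_0,U_0)=(1,0)$, such that:

1. $U_a$ is $2\pi$-periodic, is nonconstant for $a>0$, and satisfies $U_a(-\vartheta)=RU_a(\vartheta)$.
2. The functions $U_a(\omega_ax+\vartheta)$ solve (2).
3. Every solution of (2) with $\|u\|_\infty<\varepsilon$ is one of these functions.

The case $K_0=0$, $R=I$, $S=I$ is the uniqueness theorem of [6], with exponential localization of $K$ and $K'$ replaced by a second moment of $K$ alone. The part $K_0$ need not have any moment.

**Corollary 3.** Let $0<s<1$ and $F\in C^1$, with $F(u_*)=0$ and $F'(u_*)>0$. Every solution of $(-\Delta)^su=F(u)$ on $\mathbb R$ with $\|u-u_*\|_\infty$ sufficiently small is periodic and even about some point.

Cabré, Csató and Mas [5] ask whether bounded solutions of this equation obey the same classification as those of $-u''=F(u)$. Complete classifications are known for two integrable equations with $s=1/2$ [2, 16]. Corollary 3 answers the question near every such equilibrium, for all $s$ and $F$.

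The last two theorems show that each localization hypothesis is sharp.

**Theorem 4 (two moments are needed for Theorem 2).** Let $W\ge0$ be continuous, with $W(x)=o(x^2)$ as $|x|\to\infty$. There is an equation (2) with $n=1$, $K$ even and $f$ polynomial that satisfies (H2), (H3) and $\int(1+W)|K|<\infty$, and has nonperiodic solutions of arbitrarily small supremum norm.

**Theorem 5 (exponential localization is needed for center manifolds).** Let $W:[0,\infty)\to[1,\infty)$ be nondecreasing, with $\liminf_{x\to\infty}x^{-1}\log W(x)=0$. There is an even Schwartz probability density $K$, with $\int W(|x|)|K^{(l)}(x)|\,dx<\infty$ for all $l\ge0$, for which the system

$$
u=K*(u+N(u)),\qquad N(u)=\big(0,\ 0,\ u_2u_3,\ (u_1+u_3)u_4\big), \tag{3}
$$

has the following property. For every $\varepsilon>0$, the set of solutions with $\|u\|_\infty<\varepsilon$ contains affine balls of every finite dimension.

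For (3), the only real zero of $d=(1-\hat K)^4$ is $\xi=0$, and it has multiplicity eight. Yet by invariance of domain, the small solutions admit no continuous injection into any finite-dimensional space. If instead the lower limit in Theorem 5 is positive, then $W$ dominates an exponential, and the center manifold theorem of [6] applies. So, among nondecreasing weights, that theorem holds exactly for those of at least exponential growth.

### 1.3 Method

We compare a small solution on each interval of length two with the nearest periodic wave. Let $D$ be the supremum of these errors. Over a distance $x$, the amplitude can drift by $O(D|x|)$. Since the frequency depends on the amplitude, the total error is $O(Dx^2)$. Two moments are what is needed to divide by $D$ and pass to a linear limit. The limit is tangent to the periodic family, which forces $D=0$. Low frequencies do not see the phase, and this is why $K_0$ is harmless.

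The scheme is borrowed from geometric analysis: the use of integrable Jacobi fields by Allard and Almgren [1], and Simon's blow-up proof of Schauder estimates [14]. It does not give an explicit $\varepsilon$. The contraction argument of Section 2 adapts that of [6, §5].

## 2. A family of periodic waves

Assume (H1)–(H3). Replacing $K_i(x)$ by $\frac12(K_i(x)+RK_i(-x)S)$, we may assume that $K_0$ and $K_1$ each have the symmetry in (H2). Since $K_0$ is even, $RK_0=K_0S$. Also $AR=SA$, so

$$\overline{M(\xi)}=M(-\xi)=RM(\xi)R .$$

Fix a real even Schwartz function $\rho$ with $\operatorname{supp}\hat\rho\subset(-1,1)$ and $\hat\rho=1$ on $\operatorname{supp}\hat K_0\cup\{0\}$. Then $K_0=K_0*\rho$.

The matrix $M$ is $C^2$ near $1$, and

$$
\dim\ker M(1)=1,\qquad M'(1)v\notin\operatorname{Ran}M(1)\quad\text{for }0\ne v\in\ker M(1). \tag{4}
$$

Indeed, a larger kernel would give $\operatorname{adj}M(1)=0$ and hence $d'(1)=0$. If $M'(1)v+M(1)v_1=0$, then $M(\xi)(v+(\xi-1)v_1)=O((\xi-1)^2)$. Multiplying by $\operatorname{adj}M(\xi)$ again gives $d'(1)=0$.

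The map $v\mapsto R\bar v$ is an antilinear involution of $\ker M(1)$. So this kernel is spanned by a vector $v_*$ with $R\bar v_*=v_*$. Put

$$\phi(\vartheta)=\operatorname{Re}(v_*e^{i\vartheta}),\qquad \mathcal E=\mathbb C\times\operatorname{Fix}R .$$

For $q=(z,c)\in\mathcal E$, put $|q|=|z|+|c|$ and $\Lambda_q(x)=c+\operatorname{Re}(zv_*e^{ix})$. The extra parameter $c$ will absorb the far field produced by $K_0$.

**Proposition 6.** There is $r_0>0$ such that for $q=(ae^{i\vartheta},c)$ with $a\ge0$ and $|q|\le r_0$ there is a function

$$P_q(x)=c+(a\phi+V_{a,c})(\omega_{a,c}x+\vartheta)$$

with the following properties. Here $\gamma(r)\to0$ as $r\to0$.

(a) $V_{a,c}$ is $2\pi$-periodic, and $V_{a,c}(-\vartheta)=RV_{a,c}(\vartheta)$. The pair $(\omega_{a,c},V_{a,c})$ is continuous in $(a,c)$ for $a>0$. If $|q|\le r$, then $\|V_{a,c}\|_\infty\le\gamma(r)a$ and $|\omega_{a,c}-1|\le\gamma(r)$.

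(b) $P_q=K*f(P_q)+b(c)$, where $b(c)=c-\hat K(0)f(c)\in\operatorname{Fix}R$.

(c) For $|q|,|\tilde q|\le r$ and all $x$,

$$|P_q(x)-P_{\tilde q}(x)-\Lambda_{q-\tilde q}(x)|\le\gamma(r)(1+|x|)\,|q-\tilde q| .$$

*Proof.* **Linear theory.** Let $X$ be the space of continuous $2\pi$-periodic functions with $V(-\vartheta)=RV(\vartheta)$, with the supremum norm. Let $Y\subset X$ consist of the Lipschitz functions, with norm $\|V\|_\infty+\operatorname{Lip}V$. For $2\pi$-periodic $h$ and $\omega$ near $1$, put

$$T_\omega h(\vartheta)=\int K(y)h(\vartheta-\omega y)\,dy .$$

In both the supremum norm and the Lipschitz norm,

$$\|T_\omega-T_1\|\le\|\omega^{-1}K(\cdot/\omega)-K\|_{L^1}\to0\quad\text{as }\omega\to1 .$$

The contribution of $K_0$ to $T_\omega h$ is $\hat K_0(0)$ times the mean of $h$, which does not depend on $\omega$. The first moment of $K_1$ therefore gives

$$\|(T_\omega-T_{\tilde\omega})h\|_\infty\le C|\omega-\tilde\omega|\operatorname{Lip}h. \tag{5}$$

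The operator $T_1A$ is convolution on the circle with an integrable kernel. Approximating that kernel in $L^1$ by trigonometric polynomials shows that it is compact on $X$ and on $Y$. So $L=I-T_1A$ is Fredholm of index zero on both spaces. By Fourier series, its kernel is $\mathbb R\phi$. Write

$$(I-T_\omega A)\phi=\operatorname{Re}(M(\omega)v_*e^{i\vartheta})=(\omega-1)\phi_1+\phi_2(\omega),$$

where $\phi_1=\operatorname{Re}(M'(1)v_*e^{i\vartheta})$, and $\phi_2$ is a $C^2$ map into $Y$ with $\phi_2(1)=\phi_2'(1)=0$. By (4), $\phi_1\notin\operatorname{Ran}L$.

Let $X_1$ and $Y_1$ be the subspaces $L^2$-orthogonal to $\phi$. Then $\mathcal L(V,\sigma)=LV+\sigma\phi_1$ is an isomorphism $X_1\times\mathbb R\to X$ and also $Y_1\times\mathbb R\to Y$.

**The fixed point.** Put $N_c(v)=f(c+v)-f(c)-Av$ and $\omega=1+\sigma/a$. If $a=0$, take $\omega=1$. Equation (b) is equivalent to $\mathcal L(V,\sigma)=\mathcal F$, where

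$$\mathcal F(a,c,V,\sigma)=-a\phi_2(\omega)+(T_\omega-T_1)AV+T_\omega N_c(a\phi+V).$$

By (H2), $\mathcal F$ has the symmetry that defines $X$.

For small $\lambda>0$, consider

$$\mathcal B_a=\{(V,\sigma)\in Y_1\times\mathbb R:\ \|V\|_Y+|\sigma|\le\lambda a\}.$$

This set is closed in $X_1\times\mathbb R$, and $|\omega-1|\le\lambda$ on it. Restrict to $a+|c|\le r(\lambda)$, where $r(\lambda)$ is so small that $|Df-A|\le\lambda^2$ on a ball containing all arguments of $f$ that occur. Estimating the three terms gives

$$\|\mathcal F\|_Y\le C\lambda^2a+C\|T_\omega-T_1\|\lambda a=o(1)\lambda a ,$$

where $o(1)$ refers to $\lambda\to0$.

For two admissible quadruples, put $\Delta=|a-\tilde a|+|c-\tilde c|+\|V-\tilde V\|_\infty+|\sigma-\tilde\sigma|$. We have

$$a(\omega-\tilde\omega)=\sigma-\tilde\sigma-(a-\tilde a)(\tilde\omega-1), \tag{6}$$

so $a|\omega-\tilde\omega|\le\Delta$. By (5), the three terms of $\mathcal F$ change in the supremum norm by at most

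$$
\begin{gathered}
C\lambda a|\omega-\tilde\omega|+C\lambda^2\Delta,\qquad C\lambda a|\omega-\tilde\omega|+C\|T_{\tilde\omega}-T_1\|\Delta,\\
\text{and}\qquad C\lambda^2a|\omega-\tilde\omega|+C\lambda^2\Delta .
\end{gathered}
$$

The total is $o(1)\Delta$. Thus $\mathcal L^{-1}\mathcal F$ maps $\mathcal B_a$ into itself and is a contraction for the metric of $X_1\times\mathbb R$. Its fixed point $(V_{a,c},\sigma_{a,c})$ has Lipschitz constant $o(1)$ as a function of $(a,c)$. Fixed points for different $\lambda$ agree by uniqueness. This proves (a) and (b).

**Proof of (c).** From now on $o(1)$ refers to $r\to0$. We have $P_q(0)-\Lambda_q(0)=V_{a,c}(\vartheta)$ and $\operatorname{Lip}V_{a,c}=o(1)a$. Also

$$\min(a,\tilde a)\operatorname{dist}(\vartheta-\tilde\vartheta,2\pi\mathbb Z)\le\tfrac\pi2|z-\tilde z| .$$

Hence $q\mapsto P_q(0)-\Lambda_q(0)$ has Lipschitz constant $o(1)$ on $\{|q|\le r\}$.

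Next, $P_{(z,c)}(x)=P_{(ze^{i\omega x},c)}(0)$. By (6) and the Lipschitz bound for $\sigma_{a,c}$,

$$
|ze^{i\omega x}-\tilde ze^{i\tilde\omega x}-(z-\tilde z)e^{ix}|\le\big(a|\omega-\tilde\omega|+|\tilde\omega-1||z-\tilde z|\big)|x|=o(1)|x||q-\tilde q| .
$$

These two estimates give (c). ∎

## 3. Proof of Theorem 2

Let $\mathcal P=\{P_q:|q|\le r_0\}$. This family is translation invariant, and translation preserves $|q|$. The linear map $q\mapsto\Lambda_q|_{[0,1]}$ is injective. So, after reducing $r_0$, Proposition 6(c) gives

$$|q-\tilde q|\le C\|P_q-P_{\tilde q}\|_{L^\infty(0,1)}. \tag{7}$$

Using (c) again and translating, we obtain

$$|p(x)-\tilde p(x)|\le C(1+|x-t|)\,\|p-\tilde p\|_{L^\infty(t,t+1)}\qquad(p,\tilde p\in\mathcal P). \tag{8}$$

We also take $r_0$ so small that all the frequencies $\omega_{a,c}$ exceed $\max\operatorname{supp}\hat\rho$.

For a small solution $u$ of (2), define

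$$D=D(u)=\sup_{t\in\mathbb R}\ \min_{p\in\mathcal P}\|u-p\|_{L^\infty(t-1,t+1)}\le\|u\|_\infty .$$

Let $p_t=P_{q_t}$ be a minimizer at $t$. Comparison with $p=0$ and (7) give $|q_t|\le C\|u\|_\infty$.

**Step 1: quadratic growth.** If $|t-t'|\le1$, then $p_t$ and $p_{t'}$ differ by at most $2D$ on an interval of length one. Join $t$ to $x$ by at most $1+|x-t|$ such steps, and apply (8) at each step. This gives

$$|u(x)-p_t(x)|\le CD(1+|x-t|)^2. \tag{9}$$

**Step 2: low frequencies.** For $p\in\mathcal P$, the function $\rho*f(p)$ is constant and equals the mean of $f(p)$. By symmetry this mean lies in $\operatorname{Fix}S$. Therefore

$$
\begin{aligned}
(\rho*f(u))'(t)&=\big(\rho'*[f(u)-f(p_t)]\big)(t),\\
(I-S)(\rho*f(u))(t)&=(I-S)\big(\rho*[f(u)-f(p_t)]\big)(t).
\end{aligned}
$$

Now (9) gives bounds that are uniform on the whole line:

$$\|(\rho*f(u))'\|_\infty+\|(I-S)\,\rho*f(u)\|_\infty\le CD. \tag{10}$$

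We claim that $D(u)=0$ for all sufficiently small solutions. Suppose instead that there are solutions $u_j$ with $\|u_j\|_\infty\to0$ and $D_j=D(u_j)>0$. Write $p_{j,t}=P_{q_{j,t}}$ for the minimizers. After translating $u_j$, we may assume

$$\min_{p\in\mathcal P}\|u_j-p\|_{L^\infty(-1,1)}\ge D_j/2. \tag{11}$$

**Step 3: the blow-up limit.** Put

$$v_j=\frac{u_j-p_{j,0}}{D_j},\qquad f_j=\frac{f(u_j)-f(p_{j,0})}{D_j},\qquad h_j=\rho*f_j .$$

By Proposition 6(b),

$$v_j=K_1*f_j+K_0*h_j+b_j\quad\text{with constants }b_j\in\operatorname{Fix}R. \tag{12}$$

By (9) and (10), uniformly in $j$,

$$|v_j(x)|+|f_j(x)|\le C(1+x^2),\qquad \|h_j'\|_\infty+\|(I-S)h_j\|_\infty\le C .$$

Since $f$ is $C^1$, we also have $|f_j-Av_j|\le o(1)|v_j|$.

The functions $K_1*f_j$ are locally equicontinuous, because translation is continuous in $L^1((1+x^2)dx)$. The functions $K_0*h_j$ have uniformly bounded derivatives. So along a subsequence, $v_j\to v$ and $f_j\to Av$ locally uniformly.

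Put $h=\rho*Av$. Then $h_j\to h$ and $h_j'\to h'$ pointwise, so $h'$ and $(I-S)h$ are bounded. Differentiating (12) removes $b_j$, and so does applying $I-R$. Recall that $(I-R)K_0=K_0(I-S)$. Dominated convergence gives

$$(v-K_1*Av)'=K_0*h', \tag{13}$$

$$(I-R)(v-K_1*Av)=K_0*(I-S)h. \tag{14}$$

**Step 4: the function $w(t)=v(t+2\pi)-v(t)$ is bounded.** Fix $t$ and write

$$v_j=\frac{u_j-p_{j,t}}{D_j}+\frac{p_{j,t}-p_{j,0}}{D_j}.$$

By (9), the increment of the first term over $[t,t+2\pi]$ is bounded independently of $t$ and $j$. By (7) and (9), $|q_{j,t}-q_{j,0}|\le C(t)D_j$, and both parameters tend to zero. Each $\Lambda_q$ is $2\pi$-periodic, so Proposition 6(c) shows that the increment of the second term tends to zero. Hence $|w(t)|\le C$.

**Step 5: $v=\Lambda_q$ for some $q\in\mathcal E$.** Integrating (13) over $[x,x+2\pi]$ gives

$$w=K_1*Aw+K_0*\rho*Aw=K*Aw .$$

Let $\hat\zeta\in C_c^\infty(\mathbb R\setminus\{\pm1\})$. Since $d\ne0$ on its support, Wiener's lemma shows that $\hat\zeta M^{-1}$ is the Fourier transform of an integrable function. Thus $\zeta*w=0$. So $\hat w$ is supported in $\{\pm1\}$. Since $w$ is bounded, $w=\operatorname{Re}(\alpha e^{ix})$ with $M(1)\alpha=0$. Therefore

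$$v=\frac{x}{2\pi}\operatorname{Re}(\alpha e^{ix})+v_0,\qquad v_0\ \ 2\pi\text{-periodic}.$$

Let $c$ be the mean of $v_0$. As $\hat\rho$ vanishes near the nonzero integers, $h=Ac$ is constant. By (13), the function

$$v-K_1*Av=\frac1{2\pi}\operatorname{Re}\big(-iM'(1)\alpha e^{ix}\big)+v_0-K_1*Av_0$$

is constant. Its first Fourier coefficient shows that $M'(1)\alpha\in\operatorname{Ran}M(1)$, so $\alpha=0$ by (4).

For $k\ne0$, the $k$th Fourier coefficient of $v=v_0$ now lies in $\ker M(k)$. Hence $v=c+\operatorname{Re}(zv_*e^{ix})$ for some $z\in\mathbb C$. Equation (14) becomes $(I-R)M(0)c=0$. Since $M(0)$ is invertible and commutes with $R$, we get $c\in\operatorname{Fix}R$.

**Step 6: conclusion.** By Proposition 6(c),

$$\frac{u_j-P_{q_{j,0}+D_jq}}{D_j}\to v-\Lambda_q=0\quad\text{uniformly on }[-1,1].$$

This contradicts (11) and proves the claim.

By (9), every sufficiently small solution is therefore some $P_{(z,c)}$. Since it solves (2), $b(c)=0$. As $Db(0)=M(0)$ is invertible and $c$ is small, $c=0$. Theorem 2 follows with $U_a=a\phi+V_{a,0}$ and $\omega_a=\omega_{a,0}$. ∎

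## 4. Symbols that are singular at zero

Fix a real even Schwartz function $\chi$ with $0\le\hat\chi\le1$, $\hat\chi=1$ near $0$, and $\operatorname{supp}\hat\chi\subset[-\frac12,\frac12]$. For $\alpha>0$, define $G_\alpha$ by $\hat G_\alpha=(1+|\xi|^\alpha)^{-1}$.

**Lemma 7.** $G_\alpha\in L^1$, and $\int(1+x^2)|G_\alpha-\chi*G_\alpha|\,dx<\infty$.

*Proof.* Decompose $\hat\chi(\hat G_\alpha-1)$ and $(1-\hat\chi)\hat G_\alpha$ with a smooth dyadic partition of unity. The piece at $|\xi|\sim2^k$ has $l$th derivative $O(2^{-\alpha|k|-kl})$. Its inverse transform is therefore bounded by

$$C\,2^{-\alpha|k|}\,2^k(1+2^k|x|)^{-4}.$$

These bounds are summable in $L^1$. For the second symbol, $k$ is bounded below, so they are also summable in $L^1(x^2dx)$. ∎

*Proof of Corollary 3.* Normalize $u_*=0$ and $F'(0)=1$. The operator $(-\Delta)^s$ is bounded from $W^{2,1}$ to $L^1$. So a bounded distributional solution can be tested against $G_{2s}*\varphi$ for $\varphi\in C_c^\infty$. This gives

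$$u=G_{2s}*(u+F(u)).$$

Hypothesis (H1) holds with $K_0=\chi*G_{2s}$, and (H2) holds with $R=S=1$. Hypothesis (H3) holds because $d=(|\xi|^{2s}-1)/(|\xi|^{2s}+1)$. Apply Theorem 2. ∎

## 5. Proof of Theorem 1

Scale so that $c=g=1$, and translate vertically so that the constant in (1) is $\frac12$. Since $\nabla\psi$ is bounded, so is $\eta$. Put $H=\sup\eta-\inf\eta$. We repeatedly use the maximum principle for bounded harmonic functions on subdomains of a half-plane.

**Step 1: conformal variables.** Let $y_0<\inf\eta$. The function $\psi$ is bounded on $\overline\Omega\cap\{y\ge y_0\}$. In $\{y<y_0\}$, subtract from $\psi$ the Poisson integral of its trace. The remainder vanishes on the boundary and grows at most linearly. By reflection, Liouville's theorem and the condition at infinity, it equals $y_0-y$.

Thus $\psi+y$ is bounded. The maximum principle in $\Omega\cap\{y>-T\}$, with $T$ large, gives $\psi>0$ in $\Omega$. Hence $\psi_y\le0$ on the surface, and $\psi_y<0$ in $\Omega$.

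Let $Z$ map $\{\zeta=s+it:t<0\}$ conformally onto $\Omega$, with $Z(\infty)=\infty$. It extends to a homeomorphism of the closures. The function $\psi\circ Z$ is positive, harmonic and zero on the boundary, so it is a multiple of $-t$. After a dilation of $\zeta$, we have $\psi\circ Z=-t$. Therefore

$$Q:=1/Z'=(-\psi_y-i\psi_x)\circ Z$$

is bounded and continuous up to the boundary, and $\operatorname{Re}Q>0$ inside. Write $Z'=e^{\tau+i\theta}$ with $|\theta|<\pi/2$.

The harmonic function $w=\operatorname{Im}(Z-\zeta)=(y+\psi)\circ Z$ is bounded. Its trace is the surface height, so its oscillation is $H$. The gradient estimate for harmonic functions and Bernoulli's condition give

$$|Z'-1|=|\nabla w|\le CH/|t|,\qquad |Q|^2=1-2w\ \text{ on }t=0. \tag{15}$$

All constants in this section are absolute.

**Step 2: small slope implies small height.** Suppose $|\eta'|\le\varepsilon$ and $H>0$. In this step $o(1)$ refers to $\varepsilon\to0$.

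The inequalities $\pm\psi_x\le-\varepsilon\psi_y$ hold on the surface, hence in $\Omega$. So $|\theta|\le\varepsilon$ and $|(\log Z')'|\le C\varepsilon/|t|$. By (15), $|\log Z'|\le C\varepsilon$ on the line $t=-H/\varepsilon$. Integrating upward gives

$$|\log Z'(s-irH)|\le C\varepsilon\Big(1+\log\frac1{\varepsilon r}\Big),\qquad0<r\le1 .$$

Consequently $Q(s-iH)=1+o(1)$, and

$$|w(s)-w(s-iH)|\le H\int_0^1|Z'(s-irH)-1|\,dr=o(1)H .$$

On the boundary,

$$(1-2\varepsilon^2)(1-2w)\le\operatorname{Re}(Q^2)\le1-2w .$$

All three functions are bounded and harmonic, so these inequalities also hold inside. Thus $w(s-iH)=o(1)$. It follows that $H\le o(1)+o(1)H$, that is, $H=o(1)$.

From now on we assume only that $H$ is small.

**Step 3: $w$ and $\theta$ are small.** Let $m_-$ and $m_+$ be the infimum and supremum of $|Q|$ on the boundary. For $\delta>0$, the function $1/(Q+\delta)$ is bounded, and $|Q+\delta|\ge|Q|$. Apply the maximum principle to $Q$ and to $1/(Q+\delta)$, and let $\delta\to0$. This gives $m_-\le|Q|\le m_+$ everywhere.

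Since $Q\to1$ as $t\to-\infty$, (15) shows that $\inf w\le0\le\sup w$. Hence $|w|\le H$ and $|\tau|\le CH$. In particular $Z'$, $\tau$ and $\theta$ are continuous up to the boundary. On the boundary,

$$
e^\tau=(1-2w)^{-1/2},\quad w_s=e^\tau\sin\theta,\quad w_t=e^\tau\cos\theta-1,\quad \tau_s=e^{3\tau}\sin\theta. \tag{16}
$$

The trace of $\tau$ has size $O(H)$ and bounded derivative, so its $C^{1/2}$ seminorm is $O(\sqrt H)$. The Poisson formula gives $|\nabla\theta|=|\nabla\tau|\le C\sqrt{H/|t|}$. On $t=-1$ we have $|\theta|\le CH$ by (15). Integrating upward, we obtain

$$\|w\|_\infty+\|\theta\|_\infty\le C\sqrt H. \tag{17}$$

**Step 4: a convolution system.** Let $\Pi_r$ be the Poisson kernel. Then $G:=G_1=\int_0^\infty e^{-r}\Pi_r\,dr$.

Suppose that $h$ is harmonic, and that $h$ and $h_t$ are bounded and continuous up to the boundary. Then

$$h(s,0)=\int_{-\infty}^0e^t(h+h_t)(s,t)\,dt=\big(G*(h+h_t)(\cdot,0)\big)(s).$$

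This applies to $w$. It also applies to $\theta$, because $\theta_t=\tau_s$ is the Poisson integral of its trace in (16). So the traces satisfy

$$w=G*(w+e^\tau\cos\theta-1),\qquad\theta=G*(\theta+e^{3\tau}\sin\theta).$$

This system has double roots at $\pm1$. To obtain simple roots, we use its first equation only at low frequencies, and we use $w_s=e^\tau\sin\theta$ at the other frequencies.

Let $J=\mathbf 1_{(0,\infty)}-\int_{-\infty}^{\,\cdot}\chi$. This function is odd, bounded and rapidly decreasing, and $w-\chi*w=J*w_s$. Write $\chi*w=2\chi*w-\chi*w$, and substitute the first equation into the last term. We find that $u=(w,\theta)$ solves (2) with

$$
K=\begin{pmatrix}2\chi&-\chi*G&J&0\\0&0&0&G\end{pmatrix},\qquad
f(w,\theta)=\begin{pmatrix}w\\ w+e^\tau\cos\theta-1\\ e^\tau\sin\theta\\ \theta+e^{3\tau}\sin\theta\end{pmatrix},
$$

where $e^\tau=(1-2w)^{-1/2}$. We check the hypotheses.

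- (H1) holds by Lemma 7. Take for $K_0$ the matrix whose only nonzero entries are $-\chi*G$ in position $(1,2)$ and $\chi*G$ in position $(2,4)$.
- (H2) holds with $R=\operatorname{diag}(1,-1)$ and $S=\operatorname{diag}(1,1,-1,-1)$.
- For (H3), note that $A(w,\theta)=(w,2w,\theta,2\theta)$. So $M$ is triangular, and
$$d(\xi)=\Big(1-\frac{2|\xi|\hat\chi(\xi)}{1+|\xi|}\Big)\frac{|\xi|-1}{|\xi|+1}.$$
The first factor is at least $\frac13$.

**Step 5: conclusion.** By (17) and Theorem 2, if $H$ is small enough then

$$(w,\theta)(s)=U_a(\omega_as+\vartheta),\qquad a\le C\sqrt H .$$

The trace of $w$ determines $Z$ up to a real constant. So $a$ determines the wave up to translation, and $a=0$ is the flat flow. Since $w$ is periodic and even about a point, $Z-\zeta$ is periodic, and the surface is periodic and symmetric.

By the theorem of Nekrasov and Levi-Civita (see [15]), the small Stokes waves form a curve of nonflat solutions of (1) tending to the flat flow. Along it, $(w,\theta)$ varies continuously on compact sets and tends to zero uniformly. What we have proved assigns a parameter $a>0$ to each sufficiently small wave on this curve. By (7), this parameter is continuous along the curve and tends to zero. It therefore takes every value in some interval $(0,a_1)$. Choosing $\varepsilon$ so small that $C\sqrt H<a_1$ completes the proof. ∎

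## 6. Proof of Theorem 4

We construct an even kernel $\Gamma$ for the nonlocal Duffing equation

$$u''+u+\Gamma*u^3=0. \tag{18}$$

For bounded $u$, this is (2) with $f=(u,u^3)$ and $K=(e^{-|x|},\ \frac12e^{-|x|}*\Gamma)$. Here $d=(\xi^2-1)/(\xi^2+1)$, so (H2) and (H3) hold. For the moment condition it suffices to have $\int W_1|\Gamma|<\infty$, where $W_1=1+e^{-|x|}*W$ is also $o(x^2)$.

**The kernel.** Take smooth functions $\chi_0$ and $\varphi$ with values in $[0,1]$. Let $\chi_0$ be supported in $[\frac34,\frac54]$ and equal to $1$ on $[\frac78,\frac98]$. Let $\varphi$ be supported in $(-\frac14,\frac14)$, with $\varphi(0)=1$.

Let $j_0$ be large. For $j\ge j_0$, put $t_j=4^{-j}$, $k_j=1+t_j$ and $\gamma_j=h_j^2/t_j^2$, where $h_j\in(0,t_j^2)$ is an irrational number to be chosen. Define

$$\hat\Gamma(\xi)=\chi_0(|\xi|)-\sum_{j\ge j_0}\gamma_j\,\varphi\Big(\frac{|\xi|-k_j}{h_j}\Big).$$

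The bumps have disjoint supports. The $j$th contributes to $\int W_1|\Gamma|$ at most

$$2t_j^{-2}\int h_j^2\,W_1(y/h_j)\,|\check\varphi(y)|\,dy .$$

By dominated convergence, this tends to zero as $h_j\to0$. Choose $h_j$ so that it is at most $2^{-j}$.

**A finite system.** Fix a large $j$ and write $t=t_j$, $h=h_j$. For $k\in[k_j,k_j+h/4]$, put $\xi_n=k(1+nh)$. For real unknowns $c_n$, indexed by the integers $n$ with $|n|h\le\frac12$, consider

$$(\xi_n^2-1)c_n-3\hat\Gamma(\xi_n)\sum_{n_1+n_2-n_3=n}c_{n_1}c_{n_2}c_{n_3}=0. \tag{19}$$

Given a solution, let $B=\sum c_ne^{i\xi_nx}$. By (19), $c_n=0$ unless $\xi_n\in[\frac34,\frac54]$. So the frequencies of $B^3$ are at least $\frac94$, and those of $|B|^2B$ are positive. Moreover, the index range includes every integer $n$ with $\xi_n\in[\frac34,\frac54]$. It follows that $u=B+\bar B$ solves (18) exactly.

Put $P=(k^2-1)/\hat\Gamma(k)=O(t)$ and $\beta=P-(k^2-1)$. System (19) has the branch of solutions $c_0=\sqrt{P/3}$, $c_n=0$ for $n\neq0$. Along this branch its Jacobian is block diagonal. The block for $n=0$ is $-2(k^2-1)<0$. The block for the pair $\pm n$, $n\ge1$, is

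$$
\begin{pmatrix}\xi_n^2-1-2P\hat\Gamma(\xi_n)&-P\hat\Gamma(\xi_n)\\-P\hat\Gamma(\xi_{-n})&\xi_{-n}^2-1-2P\hat\Gamma(\xi_{-n})\end{pmatrix}.
$$

Write $\xi_{\pm n}=k\pm\nu$, so that $\nu=nhk\le k/2$. If $\hat\Gamma(\xi_{\pm n})=1$, the determinant of this block is

$$\Delta=\beta(2P+\beta)-\nu^2(4k^2+2P+2\beta-\nu^2).$$

**Signs at the two endpoints.** At $k=k_j+h/4$ we have $\beta=0$. At $k=k_j$ we have $\beta(2P+\beta)=(8+o(1))h^2$ as $j\to\infty$. There are three ranges of $\nu$.

- If $\nu\le t/2$, the points $k\pm\nu$ miss all the bumps, so the determinant is $\Delta$. It is negative at the right endpoint. At the left endpoint it equals $h^2\big(8+o(1)-(4+o(1))n^2\big)$, which is positive exactly when $n=1$.
- If $t/2\le\nu\le\frac1{16}$, all entries and $P$ are $O(\nu)$, and $|\hat\Gamma(k\pm\nu)-1|\le16^{-j_0}$. So the determinant is $\Delta+O(16^{-j_0}\nu^2)$. It is negative, because $\Delta\le-3\nu^2$ and $j_0$ is large.
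- If $\nu\ge\frac1{16}$, the determinant is $((k+\nu)^2-1)((k-\nu)^2-1)+O(t)$, which is negative.

Thus the full Jacobian determinant is nonzero at both endpoints and has opposite signs there.

**Bifurcation.** We use Krasnosel'skii's degree argument [12]. Take a small $\ell^1$-ball of fixed radius about the branch. The Brouwer degrees of (19) on this ball differ at the two endpoints. Hence, for some $k$, there is a solution on the boundary of the ball.

If the radius is smaller than $\min_k\sqrt{P/3}$, this solution has $c_0\ne0$ and $c_n\ne0$ for some $n\ne0$. The ratio $\xi_n/\xi_0=1+nh$ is irrational, so $u$ is not periodic. Finally, $\|u\|_\infty=O(\sqrt{t_j})\to0$. ∎

## 7. Proof of Theorem 5

For a slowly varying periodic coefficient, the top Bloch band is exponentially narrow. This is the familiar tunnelling effect. A subexponential tail of the kernel can dominate the width of the band and make it oscillate as often as we like. We build such a tail as a Riesz product.

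For $L>0$ and $0<\alpha\le\frac12$, let $b(x)=1+\alpha\cos(2\pi x/L)$. For $\kappa\in[0,\pi]$, let $\mathcal H_\kappa$ be the space of locally square integrable functions with $v(x+L)=e^{i\kappa}v(x)$, with squared norm $\int_{-L/2}^{L/2}b|v|^2$.

For real even $K\in L^1$, convolution with $K$ is diagonal in the basis $e^{i(\kappa+2\pi l)x/L}$, with entries $\hat K((\kappa+2\pi l)/L)$. So $v\mapsto K*(bv)$ is compact and self-adjoint on $\mathcal H_\kappa$, with norm at most $(1+\alpha)\|K\|_1$.

Let $E_K(\kappa)$ be the top of its spectrum. It is continuous in $\kappa$, it is an eigenvalue whenever it is positive, and

$$|E_K(\kappa)-E_{\tilde K}(\kappa)|\le2\|K-\tilde K\|_1. \tag{20}$$

**Lemma 8.** Fix $\alpha$ and a smooth even probability density $K$ supported in $[-r,r]$. There is $\mu>0$ such that, for all large $L$ and all $\kappa,\kappa'$,

$$1+\alpha/2\le E_K(\kappa)\le1+\alpha,\qquad|E_K(\kappa)-E_K(\kappa')|\le e^{-\mu L}.$$

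*Proof.* Take the test function equal to $b^{-1}\mathbf 1_{[-\sqrt L,\sqrt L]}$ on the cell $(-L/2,L/2)$. Its Rayleigh quotient tends to $1+\alpha$ as $L\to\infty$, uniformly in $\kappa$. This proves the first assertion.

Let $v$ be a normalized eigenfunction for $E_K(\kappa)$. By Cauchy–Schwarz, $\|v\|_\infty\le C$, independently of $L$. Since $b\le1$ on $[L/4,3L/4]$, the eigenvalue equation gives

$$|v(x)|\le(1+\alpha/2)^{-1}\sup_{|y-x|\le r}|v(y)|\qquad\text{for }L/4+r\le x\le3L/4-r .$$

Iterating, we find $|v|\le Ce^{-\mu L}$ within distance $r$ of $L/2+L\mathbb Z$, for some $\mu>0$.

Let $\tilde v\in\mathcal H_{\kappa'}$ agree with $v$ on the cell. It has norm one. In the quadratic form

$$\int_{-L/2}^{L/2}\int_{\mathbb R}K(x-y)\,b(y)v(y)\,b(x)\overline{v(x)}\,dy\,dx,$$

replacing $v$ by $\tilde v$ affects only pairs $x,y$ within distance $r$ of an endpoint of the cell. Hence $E_K(\kappa')\ge E_K(\kappa)-Ce^{-2\mu L}$. Exchanging $\kappa$ and $\kappa'$ finishes the proof. ∎

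**The kernel.** Let $K^0$ be a smooth even probability density supported in $[-1,1]$, and put $r_0=1$ and $\delta_0=1$. Suppose $K^{j-1}$ has been constructed, with support in $[-r_{j-1},r_{j-1}]$. Apply Lemma 8 to it with $\alpha_j=1/(2j)$, obtaining $\mu_j$. For a large $L_j\ge j$, put

$$\delta_j=2e^{-\mu_jL_j},\qquad r_j=r_{j-1}+jL_j,$$

$$K^j(x)=(1-\delta_j)K^{j-1}(x)+\tfrac12\delta_j\big(K^{j-1}(x-jL_j)+K^{j-1}(x+jL_j)\big).$$

Since $\liminf x^{-1}\log W(x)=0$, we can choose $L_j$ so that Lemma 8 applies and

$$\delta_j\le\delta_{j-1}/10,\qquad\delta_jW(r_j)(1+r_j)^j\le2^{-j}.$$

The difference $K^j-K^{j-1}$ is supported in $[-r_j,r_j]$, and its $l$th derivative has $L^1$ norm at most $2\delta_j\|\partial^lK^0\|_1$. So $K^j$ converges to an even Schwartz probability density $K$ with the stated weighted bounds. Moreover,

$$\|K-K^j\|_1\le2\delta_j/9. \tag{21}$$

**Many bounded solutions of a linear equation.** Fix $j$, take $L=L_j$ and $\alpha=\alpha_j$, and write $b_j$ for $b$. On $\mathcal H_\kappa$, translation by $\pm jL$ is multiplication by $e^{\pm ij\kappa}$. Therefore

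$$E_{K^j}(\kappa)=(1-\delta_j+\delta_j\cos j\kappa)\,E_{K^{j-1}}(\kappa).$$

Put $\ell_j=(1-\delta_j)E_{K^{j-1}}(0)$, so that $\ell_j\to1$. By Lemma 8, for $l=0,\dots,j$, the number $E_{K^j}(\pi l/j)-\ell_j$ is at least $\delta_j/2$ when $l$ is even, and at most $-\delta_j/2$ when $l$ is odd. By (20) and (21), these signs persist for $E_K$.

Hence $E_K(\kappa)=\ell_j$ for at least $j$ distinct values $\kappa\in(0,\pi)$. The corresponding eigenfunctions are bounded and continuous. Together with their complex conjugates, they are eigenvectors of translation by $L_j$ with $2j$ distinct eigenvalues, so they are linearly independent. Their real and imaginary parts span a $2j$-dimensional real space $\mathcal V_j$ of bounded solutions of

$$v=K*(\ell_j^{-1}b_jv).$$

**Solutions of (3).** For large $j$, set

$$
u_1=\ell_j^{-1}-1,\qquad u_2=\hat K(2\pi/L_j)^{-1}-1,\qquad u_3=\frac{\alpha_j}{\ell_j}\cos\frac{2\pi x}{L_j},\qquad u_4\in\mathcal V_j .
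$$

The first two equations of (3) hold because $u_1$ and $u_2$ are constant. The third holds by the choice of $u_2$. The fourth holds because $1+u_1+u_3=\ell_j^{-1}b_j$.

The first three components tend to zero uniformly as $j\to\infty$. Letting $u_4$ range over a small ball of $\mathcal V_j$ proves the theorem. ∎

## References

1. W. K. Allard, F. J. Almgren, *On the radial behavior of minimal surfaces and the uniqueness of their tangent cones*, Ann. of Math. 113 (1981).
2. C. J. Amick, J. F. Toland, *Uniqueness and related analytic properties for the Benjamin–Ono equation — a nonlinear Neumann problem in the plane*, Acta Math. 167 (1991).
3. M. Barrandon, G. Iooss, *Water waves as a spatial dynamical system; infinite depth case*, Chaos 15 (2005).
4. B. Buffoni, E. N. Dancer, J. F. Toland, *The sub-harmonic bifurcation of Stokes waves*, Arch. Ration. Mech. Anal. 152 (2000).
5. X. Cabré, G. Csató, A. Mas, *Periodic solutions to integro-differential equations: variational formulation, symmetry, and regularity*, arXiv:2404.06462.
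6. O. Cannon, A. Scheel, *Coherent structures in nonlocal systems — functional analytic tools*, arXiv:2206.11921.
7. F. Dias, G. Iooss, *Water-waves as a spatial dynamical system*, Handbook of Mathematical Fluid Dynamics II (2003).
8. G. Faye, A. Scheel, *Center manifolds without a phase space*, Trans. Amer. Math. Soc. 370 (2018); arXiv:1611.07487.
9. B. He, H. Xiao, J. Cao, *Spatially quasiperiodic gravity–capillary travelling waves in infinite depth*, arXiv:2612.10925.
10. V. M. Hur, *No solitary waves exist on 2D deep water*, arXiv:1209.1926; M. Ifrim, D. Tataru, *No solitary waves in 2-d gravity and capillary waves in deep water*, arXiv:1808.07916.
11. K. Kirchgässner, *Wave-solutions of reversible systems and applications*, J. Differential Equations 45 (1982).
12. M. A. Krasnosel'skii, *Topological Methods in the Theory of Nonlinear Integral Equations*, Pergamon, 1964.
13. A. Scheel, T. Tao, *Bifurcation to coherent structures in nonlocally coupled systems*, J. Dynam. Differential Equations 31 (2019).
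14. L. Simon, *Schauder estimates by scaling*, Calc. Var. Partial Differential Equations 5 (1997).
15. J. F. Toland, *Stokes waves*, Topol. Methods Nonlinear Anal. 7 (1996), 1–48.
16. J. F. Toland, *The Peierls–Nabarro and Benjamin–Ono equations*, J. Funct. Anal. 145 (1997).
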